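\documentclass[12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}

\title[Sums of highly convex sets]{If $A$ is highly convex then the sum set is nearly quadratic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Erd\H{o}s conjectured that a convex set of $n$ real numbers determines $n^{2-o(1)}$ sums and differences. We prove that the conjectured exponent is reached in the limit as the order of convexity grows. If $A$ is convex and its $k$th differences do not change sign, then
$$|A\pm A|\gg_k |A|^{2-O(k^{-1/6})},$$
and the corresponding bound holds for the additive energy. To our knowledge, no exponent above $5/3$ was previously available, however large $k$ is. We also prove the conjecture for the values of a smooth, strictly convex function with positive derivative on a uniform grid.
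\end{abstract}
\maketitle

\section{Introduction}

Let $A=\{a_1<\dots<a_n\}$ be a set of real numbers. Its \textit{additive energy} is
$$E(A):=|\{(a,b,c,d)\in A^4:a+b=c+d\}|,$$
and the Cauchy--Schwarz inequality gives $|A\pm A|\geq n^4/E(A)$. Write $\Delta a_i:=a_{i+1}-a_i$. The set $A$ is \textit{convex} if $\Delta^2a_i>0$ for all $i$. A conjecture of Erd\H{o}s \cite{E} states that every convex set satisfies
\begin{equation}\label{conj}
|A\pm A|\gg_\varepsilon n^{2-\varepsilon}\qquad\text{for all }\varepsilon>0.
\end{equation}
Elekes, Nathanson and Ruzsa \cite{ENR} obtained the exponent $3/2$. After improvements by Schoen and Shkredov \cite{SS}, Rudnev and Stevens \cite{RS} and others, Cushman \cite{C} reached $46/29$ for sums and $8/5+1/3440$ for differences. We understand that the recent preprint \cite{CDW} raises these to $8/5$ and $5/3$.

One expects the problem to become easier when higher differences are controlled. Call $A$ \textit{$k$-convex} if $\Delta^2a,\dots,\Delta^{k+1}a$ are all positive. Hanson, Roche-Newton and Rudnev \cite{HRR} proved that such sets satisfy
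$$|2^kA-(2^k-1)A|\gg_k n^{k+1}.$$
For two summands, the gains have been much smaller. Olmezov \cite{O} obtained the exponent $5/3$ for differences under sign conditions on higher derivatives, and Bradshaw, Hanson and Rudnev \cite{BHR} proved further sum set and energy estimates for $k$-convex sets. These exponents stay bounded away from $2$ as $k$ grows. The bound \eqref{conj} is known for particular sequences, such as integer polynomials (by the divisor bound) and the powers $i^\alpha$ (by work of Robert and Sargos \cite{RoS}).

Our main result shows that the exponent does tend to $2$. It needs only one sign condition beyond convexity, and so it applies to every $k$-convex set.

\begin{theorem}\label{main}
Let $m$ and $k$ be positive integers with $k\geq10^8m^6$. Let $A=\{a_1<\dots<a_n\}$ be convex, and suppose that either $\Delta^ka_i\geq0$ for all $i$, or $\Delta^ka_i\leq0$ for all $i$. Then
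\begin{equation}
E(A)\ll_k n^{2+\frac7m}.
\end{equation}
Consequently $|A\pm A|\gg_k n^{2-\frac7m}$.
\end{theorem}

The same argument settles the smooth case of the conjecture.

\begin{theorem}\label{smooth}
Let $g\in C^\infty[0,1]$ be strictly convex with $g'>0$, and let $A=\{g(i/n):0\leq i\leq n\}$. Then $E(A)\ll_{g,\varepsilon}n^{2+\varepsilon}$ for every $\varepsilon>0$.
\end{theorem}

The squares have energy of order $n^2\log n$, so the bound in Theorem \ref{main} cannot be replaced by $O(n^2)$. Nor does the theorem come from a bound for each individual sum. The set $\{-\sqrt i:1\leq i\leq n\}$ is $k$-convex for every $k$, and yet one of its sums has $\gg\sqrt n$ representations. We do not prove \eqref{conj} for sets which are merely convex.

We write $X\ll Y$ or $X=O(Y)$ for $|X|\leq CY$. From now on, the constant may depend on $k$ and on other parameters declared to be fixed, but not on $n$ or $A$. We assume that $n$ is large in terms of these parameters. The notation $n^{o(1)}$ stands for a quantity which is $\ll_\eta n^\eta$ for every $\eta>0$. Logarithms are binary.

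\section{Sketch of the proof}

Our argument loosely resembles the scheme which Roche-Newton \cite{RN} used for the set $(A+A)/(A+A)$, building on work of Solymosi \cite{S} and of Konyagin and Shkredov \cite{KS}. The slope of a sum of vectors in the positive quadrant is trapped between the slopes of the summands. One therefore orders the slopes and cuts them into clusters, which can be studied separately. Inside a cluster, overcounting is measured by the number of grid points on certain curves, and it is controlled by fixing suitable representatives.

For a convex set, the relevant slopes are those of the polygon with vertices $(i,a_i)$, namely the gaps $d_i:=\Delta a_i$. We cluster the elements according to their gaps, and a trapping argument lets us add up the contributions of the clusters. Now suppose that
$$a_x+a_y=a_{x'}+a_{y'},\qquad x<x',\quad y'<y.$$
Add together all the vectors $(d_j,d_i)$ with $x\leq i<x'$ and $y'\leq j<y$. The result has slope $(y-y')/(x'-x)$. So each repeated sum traps a fraction of small denominator between two ratios of gaps.

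This trap is too wide to be of much use, and higher convexity allows us to narrow it. On a short cluster, $a_x$ is extremely close to a polynomial $P(x)$. By the method of Bombieri and Pila \cite{BP}, the representations of any one sum then lie on a few algebraic curves with integer coefficients. If such a curve is rich, we can use its tangents in place of the chord above. This gives a fraction which approximates $P'(x)/P'(y)$ far better than its denominator would normally allow.

If the energy is large, there is a representative $y_0$ for which this happens for many $x$. We deduce that $P'/P'(y_0)$ is almost equal to a rational function $R\in\Q(X)$ of small height. This one representative controls every rich curve in the cluster, because all of them must then satisfy
$$R(X)\,dX+R(Y)\,dY=0$$
exactly. The integer points on such curves can be counted by divisibility.

Two tools from \cite{RN} have loose counterparts here. Since a single representative suffices, the pigeonhole principle corresponds to the Lov\'asz Local Lemma. The Bombieri--Pila method corresponds to the incidence bound, and this is where the strength of the final exponent comes from.

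\section{Preliminary results}

The quantity $E(X)^{1/4}$ is the $L^4$ mean of an exponential sum, and it increases with $X$. Hence
\begin{equation}\label{union}
E(X_1\cup\dots\cup X_r)\leq r^4\max_iE(X_i).
\end{equation}

We use three forms of the divisor bound. Fix $d\geq1$ and $\eta>0$, and let $c$ be a non-zero integer with $\omega(c)$ distinct prime factors. Then $c$ has $\ll|c|^\eta$ divisors, and $d^{\omega(c)}\ll|c|^\eta$. Moreover, the number of positive integers up to $N$ whose prime factors all divide $c$ is at most
\begin{equation}\label{rankin}
N^\eta\prod_{p\mid c}(1-p^{-\eta})^{-1}\ll(N|c|)^\eta.
\end{equation}

The following extension of the Bombieri--Pila bound to unequal boxes is due to Heath-Brown. See \cite[Theorem 15]{HB} and \cite[Theorem 1]{BHB}.

\begin{theorem}\label{boxes}
Let $F\in\Z[X,Y]$ be absolutely irreducible of degree $d$, let $B_1,B_2\geq2$ and let $\eta>0$. Let $V$ be the maximum of $B_1^iB_2^j$ over the monomials $X^iY^j$ which occur in $F$. Then the number of integer zeros of $F$ with $|x|\leq B_1$ and $|y|\leq B_2$ is
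$$\ll_{d,\eta}V^\eta B_1^{\log B_2/\log V}.$$
\end{theorem}

If $F$ is irreducible over $\Q$ but not absolutely irreducible, then each rational zero lies on two conjugate components. By B\'ezout's Theorem there are at most $d^2$ such zeros. Theorem \ref{boxes} therefore holds for these polynomials too.

The second part of the next lemma is a known quantitative form of Hilbert's Irreducibility Theorem (compare \cite{W}).

\begin{lemma}\label{thin}
Fix $d$. Let $F\in\Z[X,Y]$ be irreducible over $\Q$, with degree at most $d$ and coefficients at most $n^d$ in absolute value.
\begin{enumerate}
\item If $\deg F\geq2$, then $F$ has at most $n^{1/2+o(1)}$ zeros in $\{0,\dots,n\}^2$.
\item If $\deg_YF\geq2$, then at most $n^{1/2+o(1)}$ integers $x\in[0,n]$ satisfy $F(x,v)=0$ for some $v\in\Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take $B_1=B_2=n$ in Theorem \ref{boxes}. For (2), let $\ell(X)Y^e$ be the leading term of $F$ in $Y$. The polynomial $\ell(X)^{e-1}F(X,Y/\ell(X))$ has integer coefficients, is monic in $Y$, and is irreducible over $\Q$. Discard the $O(1)$ zeros of $\ell$. If $F(x,v)=0$, then $(x,\ell(x)v)$ is a zero of the new polynomial. Its second coordinate is a rational root of a monic integer polynomial with coefficients at most $n^{O(1)}$. It is thus an integer, bounded by some $B_2=n^{O(1)}$. Apply Theorem \ref{boxes} with $B_1=n$, noting that $B_2^2\leq V\leq n^{O(1)}$.
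\end{proof}

Fix an integer $m\geq2$. An interval $J\subset[0,n]$ is \textit{short} if its length is at most $n^{1-1/m}$. A smooth function $u$ on $J$ is \textit{tame} if $u^{(j)}\ll n^{1-j}$ on $J$ for each fixed $j\geq0$. Suppose that $u$ is tame, and that $F$ has degree less than a fixed $D$ in each variable and coefficients $O(H)$. Then Leibniz's rule gives
\begin{equation}\label{leibniz}
\frac{d^j}{dx^j}F(x,u(x))\ll Hn^{2D-j}.
\end{equation}

We need the Bombieri--Pila construction for points near a curve. Statements of this kind are well known (see \cite{Ha}), and we include a proof in order to have explicit exponents.

\begin{lemma}\label{cover}
Fix a positive integer $h$ and put $D:=16hm$. Let $u$ be tame on a short interval $J$. Consider the points $(x,v)$ such that $x\in J\cap\Z$, the number $v$ is rational with denominator at most $n^h$, and
$$|v-u(x)|\leq n^{-8hD}.$$
These points are covered by the zero sets of $O(1)$ polynomials in $\Z[X,Y]$. Each polynomial is irreducible over $\Q$, has degree less than $D$ in each variable, and has coefficients $O(n^{4hD})$.
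\end{lemma}

\begin{proof}
Put $H:=n^{4hD}$ and $t:=D^2/2$, and fix $x_0\in J$. There are $(H+1)^{D^2}$ polynomials $F$ with degree less than $D$ in each variable and coefficients in $\{0,\dots,H\}$. For each of them, expand $F(x,u(x))$ in powers of $(x-x_0)/n$. By \eqref{leibniz}, the first $t$ Taylor coefficients are $O(Hn^{2D})$. The range of each coefficient can therefore be cut into at most $H^2$ intervals of length $n^{-hD-1}$.

Since $H^{2t}<(H+1)^{D^2}$, two polynomials give the same list of intervals. Let $F\neq0$ be their difference. As $t/m=8hD$, Taylor's Theorem gives
$$F(x,u(x))\ll n^{-hD-1}+Hn^{2D-8hD}\ll n^{-hD-1}\qquad(x\in J).$$
For a point $(x,v)$ as in the statement, replacing $u(x)$ by $v$ changes this value by $O(Hn^{2D-8hD})$. Hence $|F(x,v)|<n^{-hD}$. But $F(x,v)$ is rational with denominator at most $n^{hD}$, so it is zero.

Finally, take the irreducible factors of $F$. By Gelfond's inequality, a factor in $\Z[X,Y]$ of a polynomial of bounded degree with coefficients $O(H)$ also has coefficients $O(H)$.
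\end{proof}

\begin{lemma}\label{rolle}
Fix an integer $t\geq2$. Let $\psi$ be smooth on a short interval $J$, with $|\psi^{(t)}|\leq Mn^{-t}$. Suppose that $|\psi|\leq\delta$ at $t$ distinct integers of $J$. Then, throughout $J$,
$$|\psi|+|\psi'|\ll\delta n^t+Mn^{-t/m}.$$
\end{lemma}

\begin{proof}
Let $\pi$ be the polynomial of degree less than $t$ which agrees with $\psi$ at these integers. Lagrange's formula gives $|\pi|+|\pi'|\ll\delta n^t$ on $J$. By Rolle's Theorem, each derivative of $\psi-\pi$ of order less than $t$ has a zero in $J$. Integrating repeatedly, and using $|J|\geq1$, we find that $\psi-\pi$ and its first derivative are at most $|J|^tMn^{-t}\leq Mn^{-t/m}$ in absolute value.
\end{proof}

\section{Proof of Theorem \ref{main}}

We may assume that $m\geq2$, since $E(A)\leq n^3$. Most of the work goes into the following lemma.

\begin{lemma}\label{core}
Fix $C\geq1$, $m\geq2$ and $k\geq10^8m^6$. Let $a_0<\dots<a_n$ be convex, and suppose that
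\begin{equation}\label{regular}
1\leq\Delta a_i\leq2,\qquad|\Delta^{k-1}a_i|\leq Cn^{2-k}
\end{equation}
wherever these differences are defined. Then $E(\{a_0,\dots,a_n\})\ll n^{2+6/m}$.
\end{lemma}

Let us first deduce the theorem. Translate $A$ so that $a_1=0$, and for $\ell\in\Z$ define
$$A_\ell:=\{a_i:i\geq2,\ 2^\ell\leq a_i-a_{i-1}<2^{\ell+1}\}.$$
By convexity, $A_\ell$ consists of consecutive elements of $A$. These lie in $[2^\ell,n2^{\ell+1})$, and any two of them differ by at least $2^\ell$.

Let $w:=\lceil\log n\rceil+3$, and let $A'$ be the union of the sets $A_\ell$ over one residue class modulo $w$. Take a solution of $a+b=c+d$ in $A'$, and let $A_\ell$ be the highest cluster which it meets. Call a variable \textit{large} if it lies in $A_\ell$. All other variables lie in $(0,2^\ell/4)$, so each side of the equation contains a large variable.

If exactly two variables are large, they differ by less than $2^\ell$ and are therefore equal. There are $O(n^2)$ such solutions. If exactly three are large, say $a$, $b$ and $c$, then $c$ is trapped in $(a+b-2^\ell/4,a+b)$. Thus $a$ and $b$ determine the solution, and again there are $O(n^2)$ possibilities. It follows that $E(A')\leq O(n^2)+\sum_\ell E(A_\ell)$, and \eqref{union} gives
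\begin{equation}\label{clusters}
E(A)\ll(\log n)^4\Big(n^2+\sum_\ell E(A_\ell)\Big).
\end{equation}

Each set $2^{-\ell}A_\ell$ can be cut into $O(\log n)$ runs of consecutive elements, each of which either has bounded size or satisfies \eqref{regular} with its own length in place of $n$ and with $C=O(1)$. This is the only use of the sign condition on $\Delta^ka$, and we check it in the first appendix. By Lemma \ref{core} and \eqref{union},
$$E(A_\ell)\ll(\log n)^4|A_\ell|^{2+6/m}.$$
Inserting this into \eqref{clusters} gives $E(A)\ll(\log n)^8n^{2+6/m}\ll n^{2+7/m}$, which is the assertion of Theorem \ref{main}.

\medskip

The rest of this section is the proof of Lemma \ref{core}. Define
$$B:=10^6m^3,\qquad K:=10mB,\qquad T:=2mK,\qquad L:=\lfloor n^{1-1/m}\rfloor.$$
Cover $\{0,\dots,n\}$ by $O(n^{1/m})$ clusters of the form $I=\{x_0,\dots,x_0+L\}\subset[0,n]$. By \eqref{union}, it is enough to prove that
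\begin{equation}\label{goal}
E(\{a_x:x\in I\})\ll n^{2+2/m}
\end{equation}
for each of them. Fix $I$, and let $J:=[x_0,x_0+L]$.

In the second appendix we construct a real polynomial $P$ with the following properties.
\begin{enumerate}
\item[(P1)] On $J^*:=[x_0-10L,x_0+10L]$ we have $\frac12\leq P'\leq3$, and $P^{(j)}\ll n^{1-j}$ for all $j\geq0$.
\item[(P2)] For each sum $s\in\{a_x+a_y:x,y\in I\}$, there is a tame function $\phi_s:J\to J^*$ with $P(x)+P(\phi_s(x))=s$. If $x,y\in I$ and $a_x+a_y=s$, then $|y-\phi_s(x)|\leq n^{-2T}$.
\end{enumerate}

Apply Lemma \ref{cover} to $\phi_s$ with $h=1$. The representations $(x,y)\in I^2$ of $s$ are covered by $O(1)$ irreducible curves $F=0$, where $F$ has degree less than $16m$ in each variable and coefficients $O(n^{64m})$. Assign each representation to one curve containing it. Doing this for every $s$ partitions $I^2$ into sets $Z$, which we call \textit{arcs}. Each arc comes with a sum $s$ and a polynomial $F$, and each sum has $O(1)$ arcs. Therefore
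$$E(\{a_x:x\in I\})\ll\sum_Z|Z|^2.$$
An arc is \textit{rich} if $|Z|>n^{1/m}$. The other arcs contribute at most $n^{2+1/m}$, so we need only consider rich ones.

On an arc, either coordinate determines the other. Hence the polynomial $F$ of a rich arc involves both variables. It is absolutely irreducible, by the remark after Theorem \ref{boxes}.

Also, no three points of an arc are collinear. Indeed, if $(x,y)=\theta(x',y')+(1-\theta)(x'',y'')$ for distinct points of the arc and $0<\theta<1$, then convexity gives
$$s=a_x+a_y<\theta(a_{x'}+a_{y'})+(1-\theta)(a_{x''}+a_{y''})=s.$$
So $\deg F\geq2$ for a rich arc, and Lemma \ref{thin}(1) gives
\begin{equation}\label{sqrt}
|Z|\leq n^{1/2+o(1)}.
\end{equation}

Let $G$ be the set of all points $(x,y)$ which lie in a rich arc and satisfy $F_Y(x,y)\neq0$, where $F$ is the polynomial of that arc. By B\'ezout's Theorem, $G$ omits only $O(1)$ points from each rich arc. For $(x,y)\in G$, define
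$$\sigma(x,y):=\frac{F_X(x,y)}{F_Y(x,y)}.$$
This is a rational number with denominator at most $n^{100m}$. The next lemma provides the narrow trap promised in the sketch.

\begin{lemma}\label{trap}
For every $(x,y)\in G$,
$$\left|\sigma(x,y)-\frac{P'(x)}{P'(y)}\right|\leq n^{-K}.$$
\end{lemma}

\begin{proof}
Let $Z$, $s$ and $F$ be the arc, sum and polynomial of the point, and put $\psi(z):=F(z,\phi_s(z))$. By \eqref{leibniz}, we have $\psi^{(T)}\ll n^{96m-T}$. By (P2), we have $\psi\ll n^{96m-2T}$ at the first coordinate of every point of $Z$. Since $|Z|\geq T$, Lemma \ref{rolle} gives $\psi'\ll n^{96m-2K}$ on $J$. Now
$$\psi'(x)=F_X(x,\phi_s(x))-F_Y(x,\phi_s(x))\frac{P'(x)}{P'(\phi_s(x))}.$$
Replacing $\phi_s(x)$ by $y$ changes the right-hand side by $O(n^{96m-2T})$. Divide by the non-zero integer $F_Y(x,y)$, and note that $K>96m$.
\end{proof}

If $|G|\leq n^{3/2+1/m}$, then \eqref{sqrt} shows that the rich arcs contribute $O(n^{2+2/m})$, and \eqref{goal} follows. We may therefore assume that $|G|>n^{3/2+1/m}$. Choose a representative $y_0\in I$ such that $(x,y_0)\in G$ for at least $n^{1/2+1/m}$ values of $x$.

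\begin{lemma}\label{rigid}
There are non-zero polynomials $Q,S\in\Z[X]$, of bounded degree, with coefficients at most $n^B$ in absolute value and with no common root, for which the following holds. The polynomial $Q$ has no zero in $I$, and $R:=S/Q$ satisfies
\begin{equation}\label{leaf}
R(X)\,dX+R(Y)\,dY=0
\end{equation}
identically on the complex curve $F=0$ of every rich arc.
\end{lemma}

\begin{proof}
The function $u:=P'/P'(y_0)$ is tame on $J$, with values in $[1/6,6]$. Apply Lemma \ref{cover} to $u$ with $h=100m$, so that
$$D=1600m^2,\qquad4hD+2D<B,\qquad8hD<K.$$
By Lemma \ref{trap}, the resulting curves cover all points $(x,\sigma(x,y_0))$ with $(x,y_0)\in G$. One curve contains $\gg n^{1/2+1/m}$ of these points. Its polynomial must involve $Y$, and by Lemma \ref{thin}(2) it is linear in $Y$. Write it as $Q(X)Y-S(X)$. Since it is irreducible, $Q$ and $S$ have no common root. Their coefficients, and their values on $[0,n]$, are at most $n^B$ in absolute value.

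Put $\psi:=Qu-S$ and $t:=5mB$. We have $\psi^{(t)}\ll n^{B-t}$ by \eqref{leibniz}, and $|\psi|\leq n^{B-K}$ at more than $t$ integers of $J$. Lemma \ref{rolle} gives
$$Qu-S\ll n^{B-K+t}+n^{B-t/m}\ll n^{-4B}$$
on the whole of $J$. If $Q$ vanished at some $x\in I$, then the integer $S(x)$ would vanish too, which is impossible. Hence $|Q(x)|\geq1$ and
$$R(x)=u(x)+O(n^{-4B})\qquad(x\in I).$$
In particular, $S$ has no zero in $I$.

Now let $(x,y)$ be any point of $G$. By the last estimate and Lemma \ref{trap},
$$\sigma(x,y)-\frac{R(x)}{R(y)}\ll n^{-4B}.$$
The left-hand side is a rational number with denominator at most $n^{3B}$, so it is zero. Thus, for every rich arc, the polynomial
$$F_X(X,Y)S(Y)Q(X)-F_Y(X,Y)S(X)Q(Y)$$
vanishes at $n^{1/m}-O(1)$ or more points of the irreducible curve $F=0$. By B\'ezout's Theorem it vanishes on the whole curve. Combining this with $F_X\,dX+F_Y\,dY=0$ gives \eqref{leaf}.
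\end{proof}

To finish, we show that \eqref{leaf} implies
\begin{equation}\label{last}
\sum_{Z\text{ rich}}|Z|^2\leq n^{2+o(1)}.
\end{equation}

Suppose first that $Q$ is constant. Let $W$ be a non-zero integer multiple of $\int_0^XS$, chosen to have integer coefficients of size $n^{O(1)}$. By \eqref{leaf}, the function $W(X)+W(Y)$ is constant on each rich arc. Since these arcs do not lie on lines, $\deg W\geq2$. The arcs are disjoint, so the left-hand side of \eqref{last} is at most the number of solutions in $I^4$ of
$$W(x)-W(x')=W(y')-W(y).$$
There are $O(n^2)$ solutions in which both sides vanish. For the others, fix $x$ and $x'$. Then $r:=y'-y$ divides a non-zero integer of size $n^{O(1)}$, which leaves $n^{o(1)}$ choices for $r$. For each choice, $W(y+r)-W(y)$ is a non-constant polynomial in $y$, so there are $O(1)$ choices for $y$. This proves \eqref{last}.

Suppose now that $Q$ is not constant, and let $Q_0$ be its primitive part. We claim that for each rich arc $Z$ there is a non-zero integer $c_Z$, of size $n^{O(1)}$, such that
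\begin{equation}\label{primes}
(x,y)\in Z,\quad p\text{ prime},\quad p\mid Q_0(x)\quad\Longrightarrow\quad p\mid c_ZQ_0(y).
\end{equation}

To see this, let $(\alpha,\beta)$ be a complex zero of $F$ with $Q_0(\alpha)=0$, and take a branch of the curve through this point. On the branch, $X-\alpha$ vanishes to some order $e\geq1$. Then $dX$ has order $e-1$, while $R(X)$ has order at most $-e$. So $R(X)\,dX$ has a pole. By \eqref{leaf}, so does $R(Y)\,dY$, which forces $Q_0(\beta)=0$.

Let $V(Y)$ be the resultant of $Q_0(X)$ and $F(X,Y)$ with respect to $X$. Up to a non-zero constant, it is the product of the polynomials $F(\alpha,Y)$ over the roots $\alpha$ of $Q_0$, counted with multiplicity. None of these polynomials is zero, because $F$ is absolutely irreducible and involves $Y$. Hence $V\neq0$, and every root of $V$ is a root of $Q_0$. Let $c_Z$ be the greatest common divisor of the coefficients of $V$, so that $c_Z\leq n^{O(1)}$. By Gauss's Lemma, $V/c_Z$ divides a power of $Q_0$ in $\Z[Y]$. On the other hand, $V$ lies in the ideal of $\Z[X,Y]$ generated by $Q_0(X)$ and $F$, so $Q_0(x)\mid V(y)$ for $(x,y)\in Z$. This proves \eqref{primes}.

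For $x,y\in I$, let $q(x,y)$ be the product of the primes which divide both of the non-zero integers $Q_0(x)$ and $Q_0(y)$. For each power of two $U\geq1$, define
$$Z_U:=\{(x,y)\in Z:U\leq q(x,y)<2U\}.$$
Only $O(\log n)$ values of $U$ occur. We estimate these sets in two ways.

Given $x$, there are $n^{o(1)}$ possibilities for the squarefree divisor $q$ of $Q_0(x)$. Since $Q_0$ is primitive, the condition $q\mid Q_0(y)$ confines $y$ to at most $(\deg Q_0)^{\omega(q)}=n^{o(1)}$ residue classes modulo $q$. Therefore
\begin{equation}\label{one}
\sum_{Z\text{ rich}}|Z_U|\leq n^{1+o(1)}\left(\frac nU+1\right).
\end{equation}
Next, fix a rich arc $Z$ and one of the at most $U$ values of $q$. By \eqref{primes}, every prime factor of $Q_0(x)$ divides $c_Zq$. By \eqref{rankin}, this leaves $n^{o(1)}$ possibilities for $Q_0(x)$, and hence for $x$. As $x$ determines $y$ on the arc,
\begin{equation}\label{two}
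|Z_U|\leq n^{o(1)}\min\{U,n\}.
\end{equation}
Multiplying \eqref{one} by \eqref{two} gives $\sum_{Z\text{ rich}}|Z_U|^2\leq n^{2+o(1)}$. Since $|Z|^2\ll\log n\sum_U|Z_U|^2$, we obtain \eqref{last}.

This establishes \eqref{goal}, and with it Lemma \ref{core} and Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{smooth}}

Choose $m\geq2$ with $6/m\leq\varepsilon$, and put $k:=10^8m^6$. Cut $[0,1]$ into $O_g(1)$ intervals, on each of which $\gamma\leq g'\leq2\gamma$ for some $\gamma>0$. On such an interval, the numbers $ng(i/n)/\gamma$ form a convex sequence with at most $n+1$ terms. Its gaps lie in $[1,2]$, and its differences of order $k-1$ are $O_{g,k}(n^{2-k})$. By Lemma \ref{core} its energy is $O_{g,\varepsilon}(n^{2+\varepsilon})$, and \eqref{union} completes the proof. \qed

\appendix

\section*{Appendix: Cutting $A_\ell$ into runs which satisfy \eqref{regular}}

Write $2^{-\ell}A_\ell=\{b_1<\dots<b_N\}$. The gaps lie in $[1,2]$, and the sign condition says that $\Delta^{k-1}b_i$ is monotone in $i$. Let $\rho(i):=\min\{i-1,N-i\}$. We claim that
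\begin{equation}\label{interior}
\Delta^{k-1}b_i\ll\rho(i)^{2-k}\qquad\text{whenever }\rho(i)\geq2k.\tag{A.1}
\end{equation}

Put $r:=\lfloor\rho(i)/k\rfloor$ and $\Delta_rb_j:=b_{j+r}-b_j$. Since the gaps are bounded, $\Delta_r^{k-1}b_j\ll r$. This quantity is also a sum of $r^{k-1}$ terms $\Delta^{k-1}b_{j'}$ with $j\leq j'\leq j+(k-1)(r-1)$. The average of these terms is therefore $O(r^{2-k})$. By monotonicity, $\Delta^{k-1}b_i$ lies between the averages for $j=i$ and for $j=i-(k-1)(r-1)$. This proves \eqref{interior}.

For each $j\geq0$, the indices with $2^j\leq\rho(i)<2^{j+1}$ can be split into two runs, each with at most $2^j$ elements. If $2^j<2k$, these runs have bounded size. Otherwise \eqref{interior} shows that they satisfy \eqref{regular}. Together with the two endpoints, they give the required $O(\log n)$ runs. \qed

\section*{Appendix: Construction of the polynomial $P$}

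We may assume that $a_0=0$, so that $0\leq a_x\leq2n$. Let $P$ be the polynomial of degree at most $k-2$ which agrees with $a_x$ at $x_0,\dots,x_0+k-2$. The sequence $a_x-P(x)$ vanishes at these $k-1$ consecutive points, and its differences of order $k-1$ are $O(n^{2-k})$ by \eqref{regular}. Summing $k-1$ times gives
\begin{equation}\label{newton}
a_x-P(x)\ll n^{2-k}(|x-x_0|+1)^{k-1}\qquad(x=0,\dots,n).\tag{A.2}
\end{equation}

In particular, $P\ll n$ at every integer of $[0,n]$. Lagrange interpolation at $k-1$ such integers, spaced $\gg n$ apart, gives $P^{(j)}\ll n^{1-j}$ on $[-n,2n]$. By the Mean Value Theorem, $P'$ takes the value $\Delta a_{x_0}\in[1,2]$ somewhere in $[x_0,x_0+1]$. It varies by $O(L/n)=O(n^{-1/m})$ on $J^*$, and so (P1) holds.

Since $k\geq10^8m^6$ and $T=2\cdot10^7m^5$, we have $(k-1)/m\geq2T+2$. For $x\in I$, the right-hand side of \eqref{newton} is $O(n^{1-(k-1)/m})$. Hence
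\begin{equation}\label{close}
|a_x-P(x)|\leq\tfrac14n^{-2T}\qquad(x\in I).\tag{A.3}
\end{equation}

Let $s=a_{x'}+a_{y'}$ with $x',y'\in I$. For real $x\in J$ we have $|s-P(x)-P(y')|\leq3L+1$. As $P'\geq\frac12$ on $J^*$, there is a unique $\phi_s(x)\in J^*$ with $P(\phi_s(x))=s-P(x)$. On $J^*/n$, the function $\xi\mapsto P(n\xi)/n$ has bounded derivatives of each order, and its first derivative is at least $\frac12$. Its inverse therefore has bounded derivatives of each order, and the chain rule shows that $\phi_s$ is tame.

Finally, if $x,y\in I$ and $a_x+a_y=s$, then \eqref{close} gives $|P(y)-P(\phi_s(x))|\leq\frac12n^{-2T}$. Thus $|y-\phi_s(x)|\leq n^{-2T}$, which proves (P2). \qed

\end{document}
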